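\documentclass{amsart}

\usepackage{amssymb}
\usepackage{latexsym}
\usepackage{amsmath}
\usepackage{amsthm}

\DeclareFontEncoding{OT2}{}{}
\newcommand{\Sha}{{\mbox{\fontencoding{OT2}\fontfamily{wncyr}\fontseries{m}\fontshape{n}\selectfont Sh}}}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\To}{\longrightarrow}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\tr}{\operatorname{tr}}

\newenvironment{Proof}[1][Proof]{\par\noindent{\sc #1:}}%
                      {\hspace*{\fill}\nobreak$\Box$\par\medskip}
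\newenvironment{Remark}{\par\noindent{\sc Remark:}}{\par\medskip}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\begin{document}

\title[Locally trivial torsion zero-cycles]{The local-global principle for torsion zero-cycles on the square of an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve without complex multiplication whose mod $2$ and mod $3$ representations are absolutely irreducible. We show that a torsion zero-cycle on $E\times E$ is rationally trivial if it is so over every completion of $\Q$. For an arbitrary elliptic curve over $\Q$ this holds for torsion of order prime to $6$ and, in the CM case, to the discriminant of the endomorphism ring.
\end{abstract}

\maketitle

\section{Introduction}
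Let $X$ be a smooth projective variety over a number field $k$, and let $\CH_0(X)$ be its group of zero-cycles modulo rational equivalence. We write $\Sha_0(X)$ for the kernel of the map
\[ \CH_0(X) \To \prod_v \CH_0(X_{k_v})\,,\]
where $v$ runs over the places of $k$. This group measures the failure of the local-global principle for rational equivalence. It lies in the kernel $F^2(X)$ of the Albanese map on cycles of degree zero, so it vanishes for curves. The conjectures of Bloch and Beilinson predict that $F^2(X)$, and with it $\Sha_0(X)$, is always a torsion group.

For a geometrically rational surface, work of Bloch \cite{Bloch} and Colliot-Th\'el\`ene \cite{CT90} embeds $\Sha_0(X)$ in the Tate-Shafarevich group of the N\'eron-Severi torus. Colliot-Th\'el\`ene and Sansuc \cite{CTS} conjectured that the two groups are equal, and Salberger \cite{Salberger} proved this for conic bundles. The underlying $K$-theoretic method gives good control of torsion cycles whenever $\HH^2(X,\mathcal{O}_X)=0$ (see \cite{CTR}).

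Much less is known for surfaces of positive geometric genus. The basic case is $X = E\times E$, for an elliptic curve $E/\Q$ of conductor $N$. Using constructions of Mildenhall \cite{Mildenhall} and Flach \cite{Flach}, Langer and Saito \cite{LS} showed that the $p$-primary subgroup $\CH_0(X)\{p\}$ is finite when $E$ is semistable and $p \nmid 6N$. There are similar results for $p \mid N$ \cite{Langer}, for CM curves \cite{LR} and for the Fermat quartic \cite{Otsubo}; see \cite{SaitoSato} for a general account. These arguments bound torsion cycles in terms of a Selmer group of the symmetric square of $E$. That group is typically nonzero when $p$ divides the modular degree, and they leave open whether it then gives rise to everywhere locally trivial cycles. The case of rational surfaces suggests that it should. We show that it does not.

Call a prime $p$ {\em admissible} for $E$ if $E[p]$ is an absolutely irreducible Galois module, or if $p \ge 5$ and $E$ has no complex multiplication over $\bar\Q$.

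\begin{Theorem}
\label{Main}
Let $E/\Q$ be an elliptic curve and $X = E\times E$. Then $\Sha_0(X)\{p\} = 0$ for every admissible prime $p$.
\end{Theorem}

There is no hypothesis on the reduction of $E$, at $p$ or elsewhere. If $E$ has complex multiplication, every odd prime not dividing the discriminant of its endomorphism ring is admissible, since $E$ has no rational isogeny of that degree. Outside a set of elliptic curves of density zero all primes are admissible \cite{Duke}. For such curves the whole torsion subgroup of $\CH_0(X)$ injects into $\prod_v\CH_0(X_{\Q_v})$.

For odd $p$ only the primes of bad reduction need to be tested. At a prime of multiplicative reduction the test can be made explicit.

\begin{Theorem}
\label{BadPrimes}
Let $p$ be an odd admissible prime for $E$, and let $X'$ be either $E\times E$ or the associated Kummer K3 surface. Then the map
\[ \CH_0(X')\{p\} \To \bigoplus_{\ell \mid N}\CH_0(X'_{\Q_\ell}) \]
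is injective.
\end{Theorem}

\begin{Theorem}
\label{Semistable}
Suppose $E$ is semistable with minimal discriminant $\Delta_E$, and let $p$ be an odd admissible prime (for example, any $p \ge 5$). Then $F^2(E\times E)\{p\}$ is isomorphic to a subgroup of
\[ \bigoplus_{\ell \mid N}\Z/\gcd\bigl(\ell-1,\ord_\ell\Delta_E\bigr)\Z\,.\]
\end{Theorem}

The proofs run as follows. A torsion cycle lifts to a class in $\HH^1(\Q,W)$, where $W = T_pE^{\otimes 2}\otimes\Q_p/\Z_p$, and this class lies in a Selmer group if the cycle is locally trivial. We make no attempt to bound that group. Instead we prove a weak approximation theorem which shows that the class lifts to a suitable class with $\Q_p$-coefficients once ramification is allowed at some auxiliary primes. All such classes come from $K_1$ of the surface, and this forces the cycle to vanish.

\medskip
\begin{Remark}
We do not know whether theorem \ref{Main} holds at the (at most three) inadmissible primes. The method says nothing about cycles of infinite order in $F^2(X)$, which conjecturally do not exist.
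\end{Remark}

\section{The regulator map for $E \times E$}
In this section $E/\Q$ is any elliptic curve, $X = E\times E$ and $p$ is any prime. We set
\[ T = T_pE\otimes T_pE\,,\qquad V = T\otimes\Q_p\,,\qquad W = V/T\,.\]
The letter $S$ always denotes a finite set of primes containing those which divide $Np$, and $G_S$ is the Galois group of the maximal extension of $\Q$ unramified outside $S$ and $\infty$. The two things needed later are corollary \ref{Span} and the local computations of section \ref{LocalResults}. For semistable $E$ and $p \ge 5$ the former is due to Mildenhall, Flach, Langer and Saito (see condition H1 in \cite{SaitoSato}).

\subsection{The exact sequence of Bloch}
Let $k$ be a field of characteristic zero. Elements of $\HH^1(X_k,K_2)$ are represented by finite sums $\sum (Z_i,f_i)$, where $Z_i \subset X_k$ is an integral curve, $f_i \in k(Z_i)^\times$ and $\sum\operatorname{div}(f_i) = 0$. Let $\pi$ be the tensor square of the projector $[\mathrm{diag}] - [0\times E] - [E\times 0]$ on $E$. It cuts out $F^2(X_k)$ from $\CH_0(X_k)$, and $\HH^1\otimes\HH^1$ from the geometric cohomology of $X$. By the Hochschild-Serre spectral sequence, $\pi\HH^3(X_k,\Z/p^n(2)) = \HH^1(k,T/p^n)$. Setting $\cK(k) = \pi\HH^1(X_k,K_2)$, we have the regulator map
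\[ \reg:\cK(k) \To \HH^1(k,T)\,.\]
Let $\cN(k) \subset \HH^1(k,W) \subset \HH^3(X_k,\Q_p/\Z_p(2))$ consist of the classes which vanish on a dense open subset of $X_k$. The following is the $\pi$-part of a standard consequence of the Merkurjev-Suslin theorem (see \cite[Section 3]{CTtorsion}).

\begin{Theorem}[Bloch, Merkurjev-Suslin]
\label{BlochSeq}
There is an exact sequence, functorial in $k$,
\[ 0 \To \cK(k)\otimes\Q_p/\Z_p \To \cN(k) \To F^2(X_k)\{p\} \To 0\,,\]
whose first map is induced by $\reg$.
\end{Theorem}

\subsection{Selmer groups}
We use the subspaces $\HH^1_f \subset \HH^1_g \subset \HH^1(\Q_v,V)$ of Bloch and Kato \cite{BK}. Thus $\HH^1_g$ is the whole space when $v \ne p$, and is the kernel of the map to $\HH^1(\Q_p,V\otimes B_{\mathrm{dR}})$ when $v = p$. Let $L_v$ be the image of $\HH^1_g(\Q_v,V)$ in $\HH^1(\Q_v,W)$. For $v \ne p$ this is the maximal divisible subgroup.

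\begin{Theorem}[Nekov\'a\v{r}-Nizio\l]
\label{NN}
The image of $\cK(\Q_p)$ in $\HH^1(\Q_p,V)$ lies in $\HH^1_g(\Q_p,V)$.
\end{Theorem}

This is a case of \cite[Theorem B]{NN}, which places no restriction on $p$ or on the reduction type. It follows that $\cK(\Q_v)\otimes\Q_p/\Z_p \subset L_v$ for every place $v$. So theorem \ref{BlochSeq} gives a homomorphism
\begin{equation}
\label{lambda}
\lambda_v : F^2(X_{\Q_v})\{p\} \To \HH^1(\Q_v,W)/L_v\,.
\end{equation}

For a prime $\ell$, let $1+\delta_\ell$ be the dimension of the algebra of endomorphisms of the Weil-Deligne representation of $E$ at $\ell$. This representation can be computed from $V_rE$ for any prime $r$, including $r = \ell$ \cite{SerreTate, TSaito}. If the reduction is potentially multiplicative, then $\delta_\ell = 0$. Otherwise a lift of Frobenius has characteristic polynomial $x^2-ax+\ell$ with $a \in \Z$, and hence has distinct eigenvalues. Therefore $\delta_\ell \in \{0,1\}$, and $\delta_\ell = 1$ precisely when $E$ has potentially good reduction at $\ell$ and $G_{\Q_\ell}$ acts on $V_rE$ (for $r \ne \ell$) through an abelian group.

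Let $H_S$ be the space of classes in $\HH^1(G_S,V)$ whose restriction at $p$ lies in $\HH^1_g$.

\begin{Lemma}
\label{Dimension}
$\dim H_S \le \sum_{\ell\in S}(1+\delta_\ell)$.
\end{Lemma}

\begin{Proof}
We have $V^*(1) = \End(V_pE)$. By local duality \cite[Section 3]{BK}, the quotient $\HH^1_g(\Q_\ell,V)/\HH^1_f(\Q_\ell,V)$ has the dimension of $\HH^0(\Q_\ell,V^*(1))$ if $\ell \ne p$, and that of $D_{\mathrm{cris}}(V^*(1))^{\varphi=1}$ if $\ell = p$. In both cases this is $1+\delta_\ell$. It remains to see that $\HH^1_f(\Q,V) = 0$. Write $V = \Q_p(1)\oplus\Sym^2V_pE$. The first summand contributes $\Z^\times\otimes\Q_p = 0$.

Suppose $E$ has no complex multiplication, and let $V'$ be the representation on trace zero endomorphisms of $V_pE$. Newton and Thorne \cite[Theorem 2]{NT} proved that $\HH^1_f(\Q,V') = 0$ for every $p$. The tangent space of $V'$ at $p$ and the subspace of $V'$ fixed by complex conjugation both have dimension one, and neither $V'$ nor $V'^*(1) = \Sym^2V_pE$ has global invariants. So the two Selmer groups have the same dimension \cite[II.2.2]{FPR}.

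If $E$ has complex multiplication, with quadratic character $\varepsilon$, then $\Sym^2V_pE = \varepsilon(1)\oplus V_h(2)$ for a newform $h$ of weight $3$. The Selmer group of $\varepsilon(1)$ vanishes because an imaginary quadratic field has finitely many units. That of $V_h(2)$ vanishes by Kato's finiteness theorem for noncentral critical twists \cite[Theorem 14.2]{Kato}.
\end{Proof}

\subsection{Modular units}
Suppose $E$ has potentially good reduction at a prime $q$. Over a finite extension $K/\Q_q$ it has a smooth model, whose geometric special fibre we call $\bar{E}$. Taking divisors of functions on the model of $X_K$, and viewing a divisor on $\bar{E}\times\bar{E}$ as a correspondence, gives a homomorphism
\[ \partial_q:\HH^1(X,K_2) \To \Pic(\bar{E}\times\bar{E}) \To \End(\bar{E}) \]
with $\partial_q\circ\pi = \partial_q$. Enlarging $K$ only multiplies it by a positive integer. For $q \nmid Np$ the residue of $\reg(z)$ at $q$ is the cohomology class of the boundary of $z$. In particular $\reg(z)$ is unramified at $q$ if $\partial_qz = 0$.

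\begin{Proposition}
\label{Elements}
If $\delta_\ell = 1$, there is an element $z_\ell \in \cK(\Q)$ such that $\partial_\ell z_\ell \notin \Z$, while $\partial_qz_\ell = 0$ for all other primes $q$ of potentially good reduction.
\end{Proposition}

For $\ell \nmid N$ these are the elements of Mildenhall and Flach. At additive primes we use the Igusa components of modular curves; compare Scholl's study of such boundaries in \cite{Scholl}.

\medskip
\begin{Proof}
Recall that $E$ is modular \cite{BCDT}. Let $Y$ be $X_0(m\ell^c)$ or $X_1(m\ell^c)$ over a number field $L$, where $\ell \nmid m$ and $c \ge 1$, and let $u = \Delta(\ell^c\tau)/\Delta(\tau)$. Suppose $\phi_1,\phi_2:Y \to E_L$ are morphisms which send all cusps to $0$. By the Manin-Drinfeld theorem, any homomorphism $\Jac(Y) \to E_L$ has a nonzero multiple induced by such a morphism. As the divisor of $u$ is supported on the cusps, pushing $(Y,u)$ forward along $Y \to X_L \to X$ gives an element $z \in \HH^1(X,K_2)$. We will take $z_\ell = \pi z$ for a suitable choice of these data.

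To compute $\partial_qz$, choose $K$ so large that $Y\otimes_\Q K$ has a regular semistable model to which the $\phi_i$ extend. Then
\begin{equation}
\label{Boundary}
\partial_qz = \sum_C\ord_C(u)\,(\phi_1|_C)_*\circ(\phi_2|_C)^*\,,
\end{equation}
where $C$ runs over the components of the special fibre. A component along which $j$ has a pole is rational, by the theory of the Tate curve, and contributes nothing. Since $u$ and $1/u$ are integral over $\Z[1/\ell][j]$, it follows that $\partial_qz = 0$ for $q \ne \ell$. In characteristic $\ell$, let $C_\infty$ and $C_0$ be the components of the usual integral model which contain the cusps $\infty$ and $0$. The expansion at $\infty$ shows that $\ord_{C_\infty}(u) = 0$. The Atkin-Lehner involution at $\ell$ takes $u$ to $\ell^{-12c}/u$, so $\ord_{C_0}(u) \ne 0$.

Fix a prime $r \ne \ell$. As $\delta_\ell = 1$, inertia at $\ell$ acts on $V_rE\otimes\bar\Q_r$ by $\chi\oplus\chi^{-1}$, for a Dirichlet character $\chi$ of $\ell$-power conductor.

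Suppose first that $\chi^2 = 1$. The twist $E'$ of $E$ by $\chi$ has conductor $m$ prime to $\ell$. Let $L$ be the field cut out by $\chi$ and $Y = X_0(m\ell)_L$. Take for $\phi_1,\phi_2$ the compositions of the two degeneracy maps with a parametrization $\phi:X_0(m) \to E'$ killing the cusps and an isomorphism $E'_L \simeq E_L$. The only components of positive genus are $C_\infty$ and $C_0$, both copies of $X_0(m)$. On $C_0$ one degeneracy map is the identity and the other is Frobenius. So its contribution to (\ref{Boundary}) is $\ord_{C_0}(u)\deg(\phi)$ times the Frobenius endomorphism of the reduction of $E'$, or its dual. This is not an integer. If $L \ne \Q$, the other embedding of $L$ changes the sign of both $\phi_i$ and so gives the same contribution.

Now suppose $\chi^2$ has conductor $\ell^c > 1$. The twist by $\chi$ of the newform of $E$ is a newform $g$ of level $m\ell^c$ with character $\chi^2$. Again let $L$ be the field cut out by $\chi$, and take $Y = X_1(m\ell^c)_L$ and $J = J_1(m\ell^c)$. Let $B = \prod_C\Jac(C)$ be the abelian part of the semistable reduction of $J$, so that $V_rB$ is a subquotient of $V_rJ$. Let $\mu$ act on $\Jac(C)$ as multiplication by $\ord_C(u)$. By (\ref{Boundary}) it is enough to show that the bilinear map
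\[ \Hom_L(J,E)\times\Hom_L(E,J) \To \End(V_rE)\,,\qquad (f_1,f_2) \mapsto \sum_{\sigma\in\operatorname{Gal}(L/\Q)} f_1^\sigma\circ\mu\circ f_2^\sigma \]
takes a nonscalar value. For this we may extend scalars to $\bar\Q_r$. By Faltings' isogeny theorem, $f_1$ and $f_2$ may then be any $G_L$-equivariant maps between the Tate modules. The eigenspace $U$ of $g$ for the Hecke operators of index prime to $m\ell$ is a $G_\Q$-stable summand of $V_rJ\otimes\bar\Q_r$, isomorphic to $V_rE\otimes\chi^{\pm1}$. Take $f_1$ to be the projection onto $U$ and $f_2$ the inclusion. Conjugation by $\sigma$ multiplies these by inverse scalars, so the sum is $[L:\Q]\,\mu|_U$.

By the good reduction theorem \cite[Sections 14.5--14.7]{KM} (see also \cite[Chapter 3]{MW}), the part of $V_rB$ on which the diamond operators $(\Z/\ell^c\Z)^\times$ act by primitive characters comes from $\Jac(C_\infty)\times\Jac(C_0)$. Both factors are stable under the Hecke operators above. On each of them $g$ and $\bar{g}$ occur with equal multiplicity, since endomorphisms of abelian varieties have rational characteristic polynomials. The Fricke involution exchanges the two factors, and exchanges $g$ with $\bar{g}$. Hence the plane $U$ meets each factor in a line. So $\mu|_U$ has the distinct eigenvalues $\ord_{C_\infty}(u)$ and $\ord_{C_0}(u)$.
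\end{Proof}

\begin{Corollary}
\label{Span}
The space $H_S$ is spanned by regulators of elements of $\cK(\Q)$. Consequently its image in $\HH^1(\Q,W)$ is contained in $\cK(\Q)\otimes\Q_p/\Z_p$.
\end{Corollary}

\begin{Proof}
For $\ell \in S$ let $w_\ell = \pi(\mathrm{diag},\ell) \in \cK(\Q)$. Its regulator is the Kummer class of $\ell$ in the summand $\Q_p(1)$ of $V$, up to a nonzero constant. These classes are linearly independent, and every $\partial_qw_\ell$ is an integer. By proposition \ref{Elements} and theorem \ref{NN}, the regulators of the $w_\ell$, and of the $z_\ell$ with $\ell \in S$ and $\delta_\ell = 1$, lie in $H_S$. In view of lemma \ref{Dimension} we need only check that together they are linearly independent.

Suppose $\sum a_\ell\reg(z_\ell) + \sum b_\ell\reg(w_\ell) = 0$ in $H_S$, with $a_\ell,b_\ell \in \Q_p$. By the injectivity in theorem \ref{BlochSeq},
\[ \sum z_\ell\otimes p^{-n}a_\ell + \sum w_\ell\otimes p^{-n}b_\ell = 0 \quad\text{in } \cK(\Q)\otimes\Q_p/\Z_p \]
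for all $n$. Apply $\partial_\ell$ and project to $\End(\bar{E})/\Z$, a free abelian group of finite rank. This gives $\partial_\ell z_\ell\otimes p^{-n}a_\ell = 0$ for all $n$, so $a_\ell = 0$. The $b_\ell$ must then vanish too.
\end{Proof}

\subsection{Local results}
\label{LocalResults}
We now bound the images of the maps (\ref{lambda}). This is needed only for theorems \ref{BadPrimes} and \ref{Semistable}.

\begin{Lemma}
\label{Good}
If $\ell \nmid Np$, or if $\ell = p$ is a prime of good supersingular reduction, then $\lambda_\ell = 0$.
\end{Lemma}

\begin{Proof}
Suppose $\ell \nmid Np$. Frobenius has no eigenvalue $1$ on $V$, so there are no nonzero unramified classes in $\HH^1(\Q_\ell,W)$, and the residue map $\HH^1(\Q_\ell,W) \to \HH^0(\F_\ell,W(-1))$ is an isomorphism. It is induced by the residue map from $\HH^3(X_{\Q_\ell},\Q_p/\Z_p(2))$ to $\HH^2(X_{\F_\ell},\Q_p/\Z_p(1))$. A class in $\cN(\Q_\ell)$ is supported on a curve, so its residue is also supported on a curve and comes from the divisible group $\Pic(X_{\F_\ell})\otimes\Q_p/\Z_p$. Hence $\cN(\Q_\ell) \subset L_\ell$.

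In the supersingular case $E[p]$ is absolutely irreducible over $\Q_p$ \cite[Section 1.11]{Serre}. By local duality $\HH^2(\Q_p,T) \simeq \Z_p$. So $\HH^1(\Q_p,V)$ has dimension $5$ and maps onto $\HH^1(\Q_p,W)$. The subspace $\HH^1_f$ has dimension $3$, and $\HH^1_g/\HH^1_f$ has dimension $1+\delta_p = 2$. Thus $L_p = \HH^1(\Q_p,W)$.
\end{Proof}

\begin{Lemma}
\label{Ordinary}
Let $p$ be odd. If $E$ has good ordinary reduction at $p$, then $\lambda_p = 0$. If $E$ has multiplicative reduction at $\ell$ (possibly $\ell = p$), then the image of $\lambda_\ell$ is cyclic of order dividing $\gcd(\ell-1,\ord_\ell\Delta_E)$.
\end{Lemma}

\begin{Proof}
Put $\ell = p$ in the ordinary case. Let $T_0 \subset T_pE$ be the connected or toric part, a direct summand of rank one with unramified quotient. Set $T' = (T_pE/T_0)^{\otimes2}$ and $T'' = \ker(T \to T')$, and define $V'',W',W''$ accordingly. We claim that every $x \in \cN(\Q_\ell)$ maps to zero in $\HH^1(\Q_\ell,W')$.

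In the ordinary case let $K$ be the maximal unramified extension of $\Q_p$. In the multiplicative case let $K$ be the unramified quadratic extension of $\Q_\ell$, over which the reduction is split. Restriction to $K$ is injective on $\HH^1(\Q_\ell,W')$, in the first case because Frobenius acts nontrivially on $T'$ and in the second because $p$ is odd. Lift $x$ to a class $x_n \in \pi\HH^3(X_K,\Z/p^n(2))$ supported on a curve $Z$. Let $\mathcal{E}$ be the minimal Weierstrass model over the integers of $K$. Its special fibre has a cyclic \'etale cover of degree $p^n$ corresponding to $T_pE/T_0$; for the nodal cubic this is the N\'eron polygon. It lifts to a class $\xi \in \HH^1(\mathcal{E},\Z/p^n)$. Let $\eta \in \HH^2(\mathcal{E}\times\mathcal{E},\Z/p^n)$ be the product of the two pullbacks of $\xi$.

The closure $\mathcal{Z}$ of $Z$ in $\mathcal{E}\times\mathcal{E}$ has special fibre $\mathcal{Z}_s$ of dimension one, and $\HH^2(\mathcal{Z},\Z/p^n) = \HH^2(\mathcal{Z}_s,\Z/p^n)$ by proper base change. In the ordinary case this group is zero, by Artin-Schreier theory. In the multiplicative case the cover of the nodal cubic is locally trivial for the Nisnevich topology. So $\eta|_{\mathcal{Z}_s}$ comes from Nisnevich cohomology, which vanishes above the dimension. Either way $\eta|_Z = 0$, and therefore $x_n\cup\eta = 0$. The image of $x_n\cup\eta$ under the trace map $\HH^5(X_K,\Z/p^n(2)) \to \HH^1(K,\Z/p^n)$ is, up to sign, the image of $x_n$ in $\HH^1(K,T'/p^n)$. This proves the claim.

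So $\cN(\Q_\ell)$ lies in the image of $\HH^1(\Q_\ell,W'')$. Moreover $\HH^1(\Q_\ell,V'')$ maps into $\HH^1_g(\Q_\ell,V)$. For $\ell = p$ this is because the graded pieces of $V''$ are unramified twists of $\Q_p(1)$ and $\Q_p(2)$, so that $\HH^1(\Q_p,V''\otimes B^+_{\mathrm{dR}}) = 0$. The image of $\lambda_\ell$ is thus a subquotient of the torsion subgroup of $\HH^2(\Q_\ell,T'')$. Since $T''/T_0^{\otimes2} \simeq \Z_p(1)^2$ and $\HH^2(\Q_\ell,\Z_p(1)) = \Z_p$, this torsion subgroup is the cokernel of
\[ \HH^1(\Q_\ell,\Z_p(1))^2 \To \HH^2(\Q_\ell,T_0^{\otimes2})\,.\]
In the ordinary case $T_0^{\otimes2}$ is an unramified twist of $\Z_p(2)$, and the target vanishes by duality as $p$ is odd. In the multiplicative case the target is $\HH^2(\Q_\ell,\Z_p(2)) = \mu_{p^\infty}(\Q_\ell) = \F_\ell^\times\{p\}$. On each factor the map is, up to sign, the Hilbert symbol with the Tate parameter. Evaluating on units shows that its image contains all $(\ord_\ell\Delta_E)$-th powers.
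\end{Proof}

\section{Weak approximation}
The purpose of this section is to lift Selmer classes from $W$ to $V$. For a fixed set $S$ this is usually impossible. The next theorem says that the obstructions disappear when $S$ is suitably enlarged. The use of auxiliary primes to kill a dual Selmer group is familiar from Euler system arguments such as \cite{Flach}, and from the Taylor-Wiles method.

\begin{Theorem}
\label{WA}
Suppose $p$ is admissible. For every $S$ there is a finite set of primes $S' \supset S$ such that the map $\HH^1(G_{S'},T) \to \HH^1(\Q_p,T)$ is surjective and the map
\[ \HH^2(G_{S'},T) \To \bigoplus_{v\in S'\cup\{\infty\}}\HH^2(\Q_v,T) \]
is injective.
\end{Theorem}

Let $M = \End(T_pE)$ and $A = M\otimes\Q_p/\Z_p$. The Weil pairing identifies $A$ with $\Hom(T,\mu_{p^\infty})$. The theorem rests on the following local-global principle, which is the only place where admissibility is used. The first case of the proof is Carayol's argument \cite{Carayol} that deformations are determined by their traces.

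\begin{Proposition}
\label{LocGlob}
Suppose $p$ is admissible. A class in $\HH^1(G_S,A)$ which is trivial at every prime $\ell \notin S$ is zero.
\end{Proposition}

\begin{Proof}
Let $y$ be a cocycle representing the class and let $\rho:G_S \to M^\times$ be the Galois representation. Set $D(\sigma) = y(\sigma)\rho(\sigma)$, so that
\[ D(\sigma\tau) = D(\sigma)\rho(\tau) + \rho(\sigma)D(\tau)\,.\]
We must show that $D$ is inner, i.e.\ that $D(\sigma) = [\alpha,\rho(\sigma)]$ for some $\alpha \in A$. If $\sigma$ is a Frobenius element, then $D(\sigma)$ has this form for an $\alpha$ depending on $\sigma$. Hence
\begin{equation}
\label{Trace}
\tr(D(\sigma)f) = 0 \quad\text{for all $f \in M$ commuting with $\rho(\sigma)$.}
\end{equation}
By Chebotarev's theorem, $\tr D(\sigma) = 0$ for every $\sigma \in G_S$.

Suppose $E[p]$ is absolutely irreducible, and extend $\rho$ and $D$ linearly to $\Z_p[G_S]$. Then $\rho$ maps onto $M$. If $\rho(a) = 0$, then $\tr(D(a)\rho(b)) = \tr D(ab) = 0$ for all $b$, and so $D(a) = 0$. Thus $D$ is a derivation of the matrix algebra $M$ with values in a bimodule, and every such derivation is inner.

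For odd $p$, irreducibility of $E[p]$ implies absolute irreducibility. So we may now assume that $E[p]$ is reducible, that $p \ge 5$ and, by \cite{Serre}, that $\rho$ has open image. We first check that (\ref{Trace}) holds for all $\sigma$. If $\rho(\sigma)$ is not scalar, write it as a scalar plus $p^kf$, with $f$ nonscalar modulo $p$. Its centralizer is $\Z_p+\Z_pf$, which varies continuously near $\sigma$, so (\ref{Trace}) follows by density. If $\rho(\sigma)$ is scalar and $\rho(\tau)$ is not, then $y(\sigma) = y(\sigma\tau)-y(\tau)$ is orthogonal to the centralizer of $\rho(\tau)$. These centralizers cover $M$ because the image is open, so $y(\sigma) = 0$.

Let $c$ be a complex conjugation. We may assume $D(c) = 0$. Choose a basis in which $\rho(c) = \operatorname{diag}(1,-1)$ and $\rho$ is upper triangular modulo $p$. Since $D(\sigma)$ and $D(c\sigma) = \rho(c)D(\sigma)$ both have trace zero, we can write
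\[ \rho(\sigma) = \begin{pmatrix} a_\sigma & b_\sigma\\ b'_\sigma & d_\sigma\end{pmatrix},\qquad D(\sigma) = \begin{pmatrix} 0 & \beta_\sigma\\ \beta'_\sigma & 0\end{pmatrix},\]
with $a_\sigma,d_\sigma \in \Z_p^\times$ and $b'_\sigma \in p\Z_p$. The upper right entries obey the same product rule,
\begin{equation}
\label{Product}
b_{\sigma\tau} = a_\sigma b_\tau + b_\sigma d_\tau\,,\qquad \beta_{\sigma\tau} = a_\sigma\beta_\tau + \beta_\sigma d_\tau\,.
\end{equation}
For $\sigma \in G_S$ put $\sigma^\sharp = \sigma(c\sigma c)^{-1}$. Then
\[ \rho(\sigma^\sharp) = \frac{1}{\det\rho(\sigma)}\begin{pmatrix} a_\sigma d_\sigma+b_\sigma b'_\sigma & 2a_\sigma b_\sigma\\ 2b'_\sigma d_\sigma & a_\sigma d_\sigma+b_\sigma b'_\sigma\end{pmatrix}.\]
A group is not the union of two proper subgroups, so there is a $\sigma_0$ at which the valuations of $b_\sigma$ and $b'_\sigma$ are both minimal. The same is true of $\gamma = \sigma_0^\sharp$. Write $\rho(\gamma) = \left(\begin{smallmatrix} s&b\\ b'&s\end{smallmatrix}\right)$; both $b$ and $b'$ are nonzero.

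Choose $t \in \Q_p/\Z_p$ with $\beta_\gamma = bt$. By (\ref{Product}) the set $H = \{\sigma : \beta_\sigma = b_\sigma t\}$ is a closed subgroup containing $\gamma$. We claim that $H = G_S$. If $b_\sigma = 0$, then $\rho(\sigma^\sharp)$ is lower unipotent, and (\ref{Trace}) with $f = \left(\begin{smallmatrix} 0&0\\ 1&0\end{smallmatrix}\right)$ gives $\beta_{\sigma^\sharp} = 0$. From $\sigma = \sigma^\sharp\cdot c\sigma c$ we get $\beta_\sigma = -\beta_\sigma$, so $\sigma \in H$. Now let $G_S$ act on $\Z_p$ by the isometries $x \mapsto (a_\sigma x+b_\sigma)/(b'_\sigma x+d_\sigma)$. We have just seen that $H$ contains the stabilizer of $0$. The orbit of $0$ lies in $b\Z_p$. On the other hand,
\[ b_{\gamma^n} = b\sum_{j\ge0}\binom{n}{2j+1}s^{n-2j-1}(bb')^j \]
has valuation $\ord_p(b)+\ord_p(n)$, because $p \mid bb'$ and $\ord_p(2j+1) < j$ for $j \ge 1$ when $p \ge 5$. So the points $\gamma^n\cdot0$ with $0 \le n < p^k$ are distinct modulo $p^kb$. Hence $H$ is transitive on $b\Z_p$, and the claim follows.

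The same argument for the lower left entries, with the action $x \mapsto (d_\sigma x+b'_\sigma)/(b_\sigma x+a_\sigma)$ on $p\Z_p$, shows that $\beta'_\sigma = b'_\sigma t'$ for some $t' \in \Q_p/\Z_p$. After subtracting the inner derivation given by $\operatorname{diag}(t,0)$ we may assume $t = 0$. Let $k = \min(\ord_pb,\ord_pb')$ and apply (\ref{Trace}) to $\gamma$ and $f = p^{-k}\left(\begin{smallmatrix} 0&b\\ b'&0\end{smallmatrix}\right)$. This gives $p^{-k}bb't' = 0$, so $b't' = 0$ or $bt' = 0$. In the first case $D = 0$. In the second $D$ is the inner derivation given by $\operatorname{diag}(0,t')$.
\end{Proof}

\begin{Proof}[Proof of Theorem \ref{WA}]
For $S' \supset S$ let $B_{S'}$ be the kernel of
\[ \HH^1(G_{S'},A) \To \bigoplus_{\ell\in S'\setminus S}\HH^1(\Q_\ell,A)\,.\]
Its elements are unramified outside $S$. So the $B_{S'}$ form a decreasing family of submodules of the Artinian $\Z_p$-module $\HH^1(G_S,A)$. Their intersection is zero by proposition \ref{LocGlob}, so $B_{S'} = 0$ for some $S'$. For this set consider the Poitou-Tate sequence (the inverse limit of \cite[8.6.10]{NSW} for the modules $T/p^n$),
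\begin{multline*}
\HH^1(G_{S'},T) \To \bigoplus_v\HH^1(\Q_v,T) \To \HH^1(G_{S'},A)^\vee \\
\To \HH^2(G_{S'},T) \To \bigoplus_v\HH^2(\Q_v,T)\,,
\end{multline*}
where $v$ runs over $S'\cup\{\infty\}$. By duality, $B_{S'} = 0$ means that the summands with $v \in S'\setminus S$ already map onto the middle term. So the last map is injective. Also, any class in $\HH^1(\Q_p,T)$ can be completed by classes at the primes of $S'\setminus S$ to an element of the kernel of the second map. It therefore comes from $\HH^1(G_{S'},T)$.
\end{Proof}

\begin{Corollary}
\label{Lift}
Suppose $p$ is admissible, and let $x \in \HH^1(\Q,W)$ be a class whose restriction at every place $v$ lies in $L_v$. Then $x$ lies in the image of $H_{S'}$ for some finite set $S'$.
\end{Corollary}

\begin{Proof}
Choose $S$ so that $x \in \HH^1(G_S,W)$, and take $S'$ as in theorem \ref{WA}. The image of $x$ in $\HH^2(G_{S'},T)$ is everywhere locally trivial, hence zero. So $x$ lifts to some $\tilde{x} \in \HH^1(G_{S'},V)$. By the condition at $p$, the restriction of $\tilde{x}$ at $p$ differs from an element of $\HH^1_g$ by a class coming from $\HH^1(\Q_p,T)$. Lift that class to $\HH^1(G_{S'},T)$ and subtract it from $\tilde{x}$. The result lies in $H_{S'}$ and still maps to $x$.
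\end{Proof}

\section{Proofs of the main theorems}
All three theorems follow from the fact that a torsion cycle is detected by the local invariants (\ref{lambda}).

\begin{Theorem}
\label{Detect}
Let $E/\Q$ be an elliptic curve, $X = E\times E$ and $p$ an admissible prime. Then the map
\[ (\lambda_v)_v : F^2(X)\{p\} \To \prod_v\HH^1(\Q_v,W)/L_v \]
is injective.
\end{Theorem}

\begin{Proof}
Let $z$ be in the kernel, and use theorem \ref{BlochSeq} to lift it to $x \in \cN(\Q)$. By the definition of $\lambda_v$, the restriction of $x$ at $v$ lies in $L_v$ for all $v$. By corollary \ref{Lift}, $x$ comes from $H_{S'}$ for some $S'$. By corollary \ref{Span} it then lies in $\cK(\Q)\otimes\Q_p/\Z_p$, which is the kernel of $\cN(\Q) \to F^2(X)\{p\}$. So $z = 0$.
\end{Proof}

\begin{Proof}[Proof of Theorem \ref{Main}]
A cycle which is trivial over some completion has degree zero and lies in $F^2(X)$, since $X(\Q)$ injects into $X(\Q_v)$. If it is $p$-primary torsion and trivial over every completion, then all $\lambda_v$ vanish on it and theorem \ref{Detect} applies.
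\end{Proof}

\begin{Proof}[Proof of Theorems \ref{BadPrimes} and \ref{Semistable}]
Let $p$ be odd and admissible. Then $\HH^1(\mathbb{R},W) = 0$, and $\lambda_\ell = 0$ for every $\ell \nmid N$ by lemmas \ref{Good} and \ref{Ordinary}. So by theorem \ref{Detect} the maps $\lambda_\ell$ with $\ell \mid N$ are jointly injective on $F^2(X)\{p\}$. Theorem \ref{Semistable} now follows from lemma \ref{Ordinary}. Since $N > 1$, theorem \ref{BadPrimes} for $X' = X$ follows as in the previous proof.

The Kummer surface $X'$ is the quotient by $[-1]$ of the blow-up of $X$ in $X[2]$. Over any field $k \supset \Q$, pullback therefore identifies $\CH_0(X'_k)\otimes\Z[1/2]$ with the $[-1]$-invariant part of $\CH_0(X_k)\otimes\Z[1/2]$. This is compatible with extension of $k$, so the statement for $X'$ follows from that for $X$.
\end{Proof}

\section{Examples}
Let $E$ be the curve $y^2+y = x^3+x^2-2x$, whose conductor and minimal discriminant are both $389$. It has no rational isogeny of prime degree, and $\Q(E[2])/\Q$ has Galois group $S_3$. So every prime is admissible and $\Sha_0(E\times E)$ is torsion free. Since $E(\Q)$ is torsion free as well, theorem \ref{Semistable} shows that $\CH_0(E\times E)$ has no element of odd order other than $0$. The prime $5$ is the interesting one here. The modular degree of $E$ is $40$, and its newform is congruent modulo $5$ to another newform of level $389$. The $5$-part of the adjoint Selmer group is therefore nonzero, and the vanishing of $\CH_0(E\times E)\{5\}$ cannot be read off from it.

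The curve $E = X_0(11)$ has discriminant $-11^5$, and $E[5]$ is reducible. The prime $5$ is nevertheless admissible, as are all others, so once more $\Sha_0(E\times E)$ is torsion free. Theorem \ref{Semistable} shows that the odd part of the torsion subgroup of $F^2(E\times E)$ has order $1$ or $5$. We do not know which. Our results say when a global cycle vanishes, but do not produce global cycles with prescribed local invariants.

Finally, let $E$ be the CM curve $y^2 = x^3-x$ of conductor $32$, and let $p$ be odd. The Swan conductor of $E[p]$ at $2$ is $3$. A reducible two-dimensional representation with unramified determinant has even Swan conductor, so $E[p]$ is absolutely irreducible over $\Q_2$. Thus $p$ is admissible and $\HH^2(\Q_2,T) \simeq \Z_p$. It follows that $L_2 = \HH^1(\Q_2,W)$ and $\lambda_2 = 0$. All other $\lambda_v$ vanish as above, so $F^2(E\times E)\{p\} = 0$. As $E(\Q)$ has order $4$, the torsion subgroup of $\CH_0(E\times E)$ is a $2$-group. The same then holds for the K3 surface with affine equation
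\[ z^2 = (x^3-x)(y^3-y)\,.\]

\end{document}
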